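\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Hhat}{\widehat{H}}

\title[The root invariant of Greek letter elements]{On the twisted transfer and the root invariant of Greek letter elements}
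\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mahowald and Ravenel predicted that the root invariant carries each Greek letter family in the stable stems to the next one. This was known for the passages from $p^t$ to $\alpha_t$ and from $\alpha_t$ to $\beta_t$. It is shown here that, for $p\geq 7$, the root invariant of $\beta_t$ contains a unit multiple of $\gamma_t$ for all $t$ outside a set of density zero. Using the equivariant periodicity theorem, the same is deduced for suitable divided families at each height $n\leq 2p-2$.

The main step shows that almost no member of a Greek letter family is in the image of the relevant twisted transfer. It combines a chromatic factorization with a polylogarithmic bound on the ranks along each line of the Adams-Novikov $E_2$-term.
\end{abstract}

\maketitle

\section{Introduction}

The root invariant assigns to a non-zero element $\alpha$ of the $p$-local stable stems a coset $R(\alpha)$ of non-zero elements. It is defined by the tower of stunted lens spectra $L_i$: at the first stage where the image of $\alpha$ under $S^0\to\Sigma L_i$ is essential, this image factors across the bottom cell, and $R(\alpha)$ is the set of factorizations. Mahowald and Ravenel conjectured that $R$ converts $v_n$-periodic families into $v_{n+1}$-periodic families \cite{MR87}, and proposed that each Greek letter family should be the root invariant of the preceding one \cite{MR93}.

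The first two steps are established. By Mahowald and Ravenel \cite{MR93} and Sadofsky \cite{Sad}, $\alpha_t\in R(p^t)$ for $p\geq 3$ and $\beta_t\in R(\alpha_t)$ for $p\geq 5$. The second step has been studied at small primes by Behrens \cite{Beh06,Beh07} and Quigley \cite{Qui}. Beyond this there are individual values, such as $R(\beta_1)=\beta_1^p$ \cite{Beh06} (see also \cite{ZZ}), and there is indirect evidence from blueshift for Tate spectra \cite{MS,AMS,Hua}. It appears that the root invariant has not been calculated on any infinite family of height two or more.

This paper treats the remaining steps for \emph{almost all} $t$, which means for $t$ outside a set of natural density zero. Theorem \ref{thm:beta} states that, for $p\geq 7$ and up to a unit,
\[
\gamma_t\in R(\beta_t)\qquad\text{for almost all } t .
\]
Theorem \ref{thm:higher} gives, for each prime $p$ and each $1\leq n\leq 2p-2$, exponents $i_0,\dots,i_n$ such that, up to a unit,
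\[
\alpha^{(n+1)}(1,i_0,\dots,i_{n-1};t)\in R\big(\alpha^{(n)}(i_0,\dots,i_{n-1};t)\big)
\]
for almost all multiples $t$ of $i_n$. Here $\alpha^{(n)}(i_0,\dots,i_{n-1};t)$ is the homotopy class associated to $v_n^t/p^{i_0}v_1^{i_1}\cdots v_{n-1}^{i_{n-1}}$. Exceptions do occur, as $R(\beta_1)$ shows. The exceptional set is not determined here, and the conjecture for arbitrary periodic families remains open.

Such a calculation has two halves. The expected class must be exhibited on the bottom cell of $L_i$, and it must be shown to be essential there. The second half says that the class is not in the image of the twisted transfer $L_{i+1}\to S^{i+1}$. This is the main difficulty (compare the alternative described in \cite[Section 5]{Beh06}), since the number of cells which could contribute grows with $t$.

The approach to the transfer has a parallel in Powell's study of the double transfer \cite{Pow}. There, the homology of stunted projective spectra is described by Laurent series, and a chromatic factorization replaces classes in $\mathrm{Ext}^2$ by comodule primitives. Section \ref{sect:chromatic} sets up such a factorization for $L_i$ at every height, using the tails of the $p$-series as regular sequence. At height two, Powell controls the result by the Hattori-Stong theorem and the $f$-invariant. Here their place is taken by a rank estimate, Theorem \ref{thm:rank}, which is proved by Frobenius descent. A counting argument (Proposition \ref{prop:count}) then shows that the chromatic connecting morphisms are injective for almost all $t$, and this gives the result on the transfer, Theorem \ref{thm:transfer}.

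The first half is dealt with in Section \ref{sect:root}. For $\beta_t$ it is proved directly, for every $t$. For the higher families it is deduced from the equivariant periodicity theorem of Burklund, Hausmann, Levy and Meier \cite{BHLM}. That preprint, which relies on forthcoming work of Burklund, is used only for Theorem \ref{thm:higher}.

\tableofcontents

\section{Chromatic factorization for stunted lens spectra}
\label{sect:chromatic}

This section describes the $BP$-homology of the stunted lens spectra and the short exact sequences which play the role of the chromatic resolution.

Spectra are $p$-local and $q=2p-2$. Write $A=BP_*$ and $\Gamma=BP_*BP$, with the Araki generators $v_i$, where $v_0=p$, and put $I_h=(v_0,\dots,v_{h-1})$. Algebraic degrees are half the topological ones; thus $|v_i|=p^i-1$ and $H^s_k(M):=\mathrm{Ext}^{s,2k}_\Gamma(A,M)$. The general reference is \cite{Rav}.

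\subsection{Twisted transfers and root invariants}
\label{subsect:defs}

For $i\in\Z$, let $L_i$ be the stunted lens spectrum with one cell in each dimension $\geq i$, so that $L_{2j}$ is the Thom spectrum of $j$ times the canonical complex line bundle on $BC_p$. The twisted transfer $\tau_i$ is defined by the cofibre sequence
\[
S^i\to L_i\to L_{i+1}\xrightarrow{\ \tau_i\ } S^{i+1}.
\]
The Tate construction provides compatible maps $u:S^0\to\Sigma L_i$.

\begin{defn}
For $\alpha,\alpha'\in\pi_*S^0$, write $\alpha'\in R(\alpha)$ if, for some $i$, the class $u\alpha\in\pi_*\Sigma L_i$ is non-zero and is the image of $\alpha'$ under the inclusion of the bottom cell.
\end{defn}

The spectra $L_i$ split compatibly into $p-1$ summands, the $j$th having its cells in the dimensions congruent to $2j-1$ and $2j$ modulo $q$. The summand $j=0$ is the stunted $B\Sigma_p$, written $P_i$. The map $u$ factors across $\Sigma P_i$, so the definition agrees with that of \cite{MR93}.

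\begin{nota}
A generalized Moore spectrum with exponents $(i_0,\dots,i_{n-1})$ is obtained from $S^0$ by successively coning off self maps which induce $v_0^{i_0},\dots,v_{n-1}^{i_{n-1}}$ in $BP$-homology. Suppose that it has a self map $f$ inducing $v_n^{i_n}$. For $t$ a positive multiple of $i_n$, let $\alpha^{(n)}(i_0,\dots,i_{n-1};t)\in\pi_*S^0$ be the composite of the inclusion of the bottom cell, $f^{t/i_n}$, and the projection to the top cell.
\end{nota}

In particular, $\beta_t=\alpha^{(2)}(1,1;t)$ and $\gamma_t=\alpha^{(3)}(1,1,1;t)$, which are defined using the Smith-Toda complexes $V(1)$ and $V(2)$ \cite{Smi,Tod}.

\subsection{The comodules $N_m$}

Let $F$ be the formal group law over $A$, so that $[p](x)=\sum^F v_ix^{p^i}$, where $|x|=-1$. Put
\[
Y=A[[x]]\big/\big([p](x)/x\big),\qquad N_m=Y[x^{-1}]/x^mY\quad(m\in\Z).
\]
The ring $Y$ has no $x$-torsion and $Y/x=A/p$. Define $Y_\Gamma$ in the same way, with $\Gamma$ in place of $A$. The right unit extends to a ring morphism $\psi:Y\to Y_\Gamma$, sending $x$ to the composition inverse of $\sum^F t_ix^{p^i}$, and this makes $N_m$ a comodule.

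Since $BP^*(L_{2m-1})=x^mY$, duality gives the standard isomorphism of comodules
\[
BP_*(\Sigma L_{1-2m})\cong N_m
\]
(cf.\ \cite{AMS}). The map $u$ induces the unit $A\to N_m$, and the collapse maps induce the projections $\pi:N_m\to N_{m-1}$. The bottom two cells of $\Sigma L_{-1-2m}$ form a Moore spectrum, with homology $x^mA/p\subset N_{m+1}$.

\begin{nota}
For $j\geq 0$, put $\sigma_j=p^{j+1}-p^j$ and define $z_j,y_j\in Y$ by
\[
x^{p^{j+1}}z_j=\sideset{}{^F}\sum_{i\leq j}v_ix^{p^i}=[-1]\Big(\sideset{}{^F}\sum_{i>j}v_ix^{p^i}\Big),
\qquad y_j=x^{\sigma_j}z_j .
\]
Thus $y_0=p$ and $z_j\equiv -v_{j+1}$ modulo $x$. Write $\fz_j=(z_0,\dots,z_{j-1})$.
\end{nota}

These elements express the familiar blueshift relation between $v_j$ and $v_{j+1}$ (compare \cite{AMS,Beh06,BHLM}).

\begin{lem}
\label{lem:z}
\
\begin{enumerate}
\item If $\fb$ is generated by finitely many monomials in the $z_j$, then $Y/\fb$ and $Y_\Gamma/\fb$ have no $x$-torsion.
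\item $y_j\equiv v_j$ modulo $\fz_j$, and $\psi(y_j)\equiv y_j$ modulo $x^{\sigma_j}\fz_jY_\Gamma$. In particular, the ideals $\fz_j$ are invariant.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $xa=\sum b_i\mu_i$, where the $\mu_i$ are the generating monomials. Modulo $x$, this is a relation between monomials in a polynomial algebra over $\Fp$. Such relations are generated by the evident two-term ones, and these lift. Subtracting a lifted relation makes each $b_i$ divisible by $x$, so that $a\in\fb$. This proves (1).

The identity $x^{p^j}y_j=x^{p^j}z_{j-1}+_Fv_jx^{p^j}$ gives the first congruence. By induction, $\fz_j$ and $I_j$ generate the same ideal once $x$ is inverted. As $v_j$ is invariant modulo the invariant ideal $I_j$, the element $\psi(y_j)-y_j$ lies in $\fz_jY_\Gamma[x^{-1}]\cap x^{\sigma_j}Y_\Gamma$. This intersection is $x^{\sigma_j}\fz_jY_\Gamma$, by (1).
\end{proof}

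\subsection{Standard families}

Fix $n\geq 1$ and put $\fm=\fz_n$. A \emph{family} is a sequence of comodules $M=(M_m)_{m\in\Z}$, and $H^s_{(k,m)}(M):=H^s_k(M_m)$. A morphism of families has bidegree $(k,m)$ if it raises the degree by $k$ and the index by $m$. Put
\[
\be_j=(p^j-1,\sigma_j),\qquad \be=\be_n .
\]
For $1\leq c\leq\infty$ and $\fb$ an ideal of $Y$, let
\[
M(c,\fb)_m=(x^{m-c}Y/x^mY)\otimes_Y Y/\fb .
\]
Thus $M(\infty,0)=N$. The family $B:=M(1,0)$ has $B_m=x^{m-1}A/p$.

\begin{defn}
The family $M(c,\fb)$ is \emph{standard of level $h$}, where $0\leq h\leq n$, if $\fb=(z_0^{i_0},\dots,z_{h-1}^{i_{h-1}})$ for powers $i_0\leq\dots\leq i_{h-1}$ of $p$, and if either $c=1$, or $h\geq 1$ and $i_0=1$. Its \emph{size} is the largest of the finite numbers among $c$ and the $i_j$.
\end{defn}

\begin{lem}
\label{lem:standard}
A standard family $M=M(c,\fb)$ consists of comodules which are killed by $p$. Suppose that its level $h$ is less than $n$, and let $r$ be a power of $p$ which is at least the size of $M$.
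\begin{enumerate}
\item Multiplication by $y_h^r$ is an injective endomorphism of $M$ of bidegree $r\be_h$. Its cokernel $M'$ is standard of level $h+1$ and, for each $\mu\geq 1$, there is an exact sequence
\begin{equation}
\label{eqn:y}
0\to M/\fm^{\mu}\xrightarrow{\ y_h^r\ }M/\fm^{\mu+r}\to M'/\fm^{\mu+r}\to 0 .
\end{equation}
The same holds for $M=N$, with $h=0$ and $r=1$.
\item If $c<\infty$, then $x^r$ is an automorphism of $M$ of bidegree $(-r,r)$.
\item If $c=\infty$ and $c'<\infty$, then the sequence
\begin{equation}
\label{eqn:pi}
0\to M(c',\fb)\to M\xrightarrow{\ \pi^{c'}\ }M\to 0
\end{equation}
is exact, and remains so modulo any ideal as in Lemma \ref{lem:z}(1). The same holds for $M=N$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $p=x^{p-1}z_0$ kills $M$. Lemma \ref{lem:z}(2) gives
\[
\psi(y_j^r)\equiv y_j^r \mod x^{r\sigma_j}(p,z_0^r,\dots,z_{j-1}^r)
\]
for any power $r$ of $p$. Hence $\fb+(p)$ is invariant and $y_h^r$ is a morphism of comodules. Similarly, $\psi(x^r)\equiv x^r$ modulo $x^r(p,x^r)$, which gives (2). By Lemma \ref{lem:z}(1), the exactness statements can be checked on the graded modules associated to the filtration by powers of $x$. There they are statements about monomial ideals of $\Fp[v_1,v_2,\dots]$, and are clear.
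\end{proof}

\subsection{The Adams operation}

The following is a variant of a known torsion bound for the sphere (see \cite[Section 2]{Bur}).

\begin{lem}
\label{lem:adams}
The groups $H^s_k(N_m/\fm^\mu)$ and $H^s_k(A/I_{n+1}^\mu)$ are killed by $(1+p)^k-1$.
\end{lem}

\begin{proof}
The automorphism $[1+p]$ of a formal group commutes with all isomorphisms, so it induces a natural automorphism $\Psi$ of graded comodules. On primitives of degree $k$, $\Psi$ is multiplication by $(1+p)^{\pm k}$, the sign depending on conventions. The same is then true on the derived functors $H^s_k$. On the other hand, $\Psi$ is the identity on $A$, and on $N_m$ it is the $A$-linear substitution $x\mapsto[1+p]^{\pm1}(x)$. This is also the identity, since $[p](x)=0$ in $Y$.
\end{proof}

\section{Rank estimates}
\label{sect:rank}

The aim of this section is to show that, in a fixed cohomological degree, the cohomology of a standard family has polylogarithmic rank. The estimate is made on the initial term of the algebraic Novikov spectral sequence.

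\subsection{Passage to the additive formal group}

Let $\cP=\Fp[t_1,t_2,\dots]$ be the Hopf algebra of the series $t(x)=x+\sum t_ix^{p^i}$ under composition. Let $Q=\Fp[a_0,a_1,\dots]$ and $a(x)=\sum a_ix^{p^i}$, and put
\[
Z=Q[[x]]\big/\big(a(x)/x\big),\qquad W_m=Z[x^{-1}]/x^mZ .
\]
The substitutions $a\mapsto a\circ t$ and $x\mapsto t^{-1}(x)$ make $Q$ and $W_m$ into $\cP$-comodules, and $a_0$ is invariant. Define $z_j\in Z$ by $x^{p^{j+1}}z_j=\sum_{i\leq j}a_ix^{p^i}$. Then $Z$ is the $x$-adic completion of $\Fp[x,z_0,z_1,\dots]$, and
\begin{equation}
\label{eqn:az}
a_0=x^{p-1}z_0,\qquad a_j=x^{\sigma_j}z_j-z_{j-1}\quad(j\geq 1).
\end{equation}

\begin{nota}
\
\begin{enumerate}
\item For $w\geq 0$, the $w$-grading is given by $|a_i|=p^{i+w}-1$, $|t_i|=p^{i+w}-p^w$ and $|x|=-p^w$.
\item For a graded $\cP$-comodule $M$, put $\hh^s_k(M)=\dim H^s_k(\cP;M)$.
\item $\Phi M$ is the comodule obtained by composing the coaction of $M$ with the $p$th power map of $\cP$. If $M$ is graded over $\cP$ with its $(w+1)$-grading, then $\Phi M$ is graded over $\cP$ with its $w$-grading.
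\item A function of $(k,m)$ is \emph{small} if it is at most $C\log^C(3+|k|+|m|)$, for some constant $C$.
\end{enumerate}
\end{nota}

The comodule $W_m$ is of finite type and vanishes in degrees $\leq -p^wm$. For $w\geq 1$, $Q$ is connected and of finite type.

\begin{lem}
\label{lem:twist}
Give $Q/a_0$ and $W_m/z_0$ the $w$-grading. Then $Q/a_0\cong\Phi Q$, and $W_m/z_0$ has a filtration with quotients $x^j\Phi W_{\lceil (m-j)/p\rceil}$, for $0\leq j<p$. Here the comodules to which $\Phi$ is applied have the $(w+1)$-grading.
\end{lem}

\begin{proof}
The assignment $a_i\mapsto a_{i+1}$ gives $\Phi Q\cong Q/a_0$. Together with $x\mapsto x^p$, it embeds $\Phi Z$ in
\[
Z/z_0=(Q/a_0)[[x]]\Big/\Big(\sum_{i\geq1}a_ix^{p^i-p}\Big),
\]
which is free over $\Phi Z$ on $1,x,\dots,x^{p-1}$. Since $t^{-1}(x)-x$ is a series in $x^p$, the filtration by the spans of $1,\dots,x^j$ is invariant.
\end{proof}

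\subsection{The de Rham complex}

Let $M$ be $Q$ or $W_m$. Differentials are taken with $a_0$ constant. For $Q$, let $\Omega$ be the free $Q$-module on $da_1,da_2,\dots$. For $W_m$, let $\Omega$ be the module of continuous differentials of $Z$ with a logarithmic pole along $x$. It is topologically free on $\omega=dx/x$ and $dz_1,dz_2,\dots$, and $dz_0=z_0\omega$. In both cases write $\Omega^b$ for the exterior powers; the de Rham complex $(M\otimes\Omega^\bullet,d)$ is a complex of comodules. Let $\cH^b$ be its cohomology.

\begin{lem}
\label{lem:deRham}
Let $w\geq 1$.
\begin{enumerate}
\item $M\otimes\Omega^b$ has an increasing filtration whose quotients are shifts of $Q$, respectively of comodules $W_{m'}$. The number of quotients which are non-zero in some degree $\leq k$ is small. For these, the shifts and the indices $m'$ are $O(1+|k|+|m|)$.
\item There is an isomorphism of comodules
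\[
\cH^b\cong\bigoplus_{0\leq i<p}a_0^i\,\Phi(M_{(i)}\otimes\Omega^b),
\]
where $M_{(i)}$ is $Q$, respectively $W_{\lceil(m-(p-1)i)/p\rceil}$, and the degrees in $M_{(i)}\otimes\Omega^b$ are multiplied by $p$.
\item The morphism $a_0d:M\to M\otimes\Omega$ induces zero on $H^*(\cP;-)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The form $dx$ is invariant, and $da_j$ is invariant modulo $da_1,\dots,da_{j-1}$. By (\ref{eqn:az}), after inverting $x$ the span of $\omega,dz_1,\dots,dz_j$ is that of $dx,da_1,\dots,da_j$. Thus, in the case of $W_m$, the module $\Omega$ has an invariant filtration with quotients $x^{-1}Z\,dx$ and $x^{-\sigma_j}Z\,da_j$. In the case of $Q$ the quotients are $Q\,da_j$. Take the induced filtration of $\Omega^b$. Only the indices $j$ with $p^j=O(1+|k|+|m|)$ contribute in degrees $\leq k$.

(2) The map is given by the inverse Cartier operator $f\mapsto f^p$, $df\mapsto f^{p-1}df$, $\omega\mapsto\omega$, which is natural and hence compatible with the coaction. For $Q$ it is bijective by Cartier's theorem \cite[Theorem 7.2]{Kat}. For $W_m$, the complex is the tensor product of the de Rham complex of $\Fp[z_1,z_2,\dots]$ with the two-term complex
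\[
x^ez_0^l\mapsto(e+l)\,x^ez_0^l\,\omega\qquad(e<m,\ l\geq 0).
\]
A monomial with $p\mid e+l$ is uniquely of the form $a_0^i(x^{e'}z_0^{l'})^p$ with $0\leq i<p$. The condition $e<m$ becomes $e'<(m-(p-1)i)/p$, and bijectivity follows.

(3) Let $\nabla:M\to M\otimes V$ be as in Lemma \ref{lem:cartan}. Its composite with $M\otimes V\to M\otimes\Omega$ is induced by the continuous derivation which sends $a_j$ to $a_0\,da_j$ and $x$ to $-\sum_{i\geq1}x^{p^i}da_i$. The last expression equals $a_0\,dx$, because $a(x)=0$ in $Z$. The composite is therefore $a_0d$, and Lemma \ref{lem:cartan} applies.
\end{proof}

\subsection{The estimate}

\begin{prop}
\label{prop:graded}
For each $s\geq 0$ and $w\geq 1$, the functions $\hh^s_k(Q)$ and $\hh^s_k(W_m)$ are small.
\end{prop}

\begin{proof}
The result is proved first for $M=Q$ and then for $M=W_m$. In each case, use induction on $s$, for all $w\geq1$ simultaneously. By Lemmas \ref{lem:twist}, \ref{lem:deRham} and \ref{lem:inflation}, the inductive hypothesis implies that $\hh^j$ is small for $j<s$ on each of the comodules
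\[
M\otimes\Omega^b,\qquad \cH^b,\qquad (Q/a_0)\otimes\Omega\ \text{ or }\ (W_m/z_0)\otimes\Omega .
\]

First, the rank of $d_*:H^s(\cP;M)\to H^s(\cP;M\otimes\Omega)$ is small. By Lemma \ref{lem:deRham}(3), it suffices to bound the kernel of $a_0$ on the target. For $M=Q$, this kernel is a quotient of $H^{s-1}(\cP;(Q/a_0)\otimes\Omega)$. For $M=W_m$, multiplication by $a_0$ factors as
\[
W_m\hookrightarrow W_{m+p-1}\twoheadrightarrow W_m .
\]
The first map has cokernel $W_{m+p-1}/z_0$, which contributes in cohomological degree $s-1$. The kernel of the second is filtered by $p-1$ shifts of $Q/a_0$. These contribute in degree $s$, and are covered by the case of $Q$, already proved.

Next, let $C^b$ be the quotient of $M\otimes\Omega^b$ by the exact forms. The exact sequence
\[
0\to\cH^b\to C^b\to M\otimes\Omega^{b+1}\to C^{b+1}\to 0
\]
gives
\[
\hh^j(C^b)\leq \hh^j(\cH^b)+\hh^j(M\otimes\Omega^{b+1})+\hh^{j-1}(C^{b+1}).
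\]
By iteration, $\hh^{s-1}(C^1)$ is small. For $b=0$, where $C^0=M$, the same sequence gives
\[
\hh^s_k(M)\leq\hh^s_k(\cH^0)+\mathrm{rank}(d_*)+\hh^{s-1}_k(C^1).
\]

Finally, apply Lemmas \ref{lem:deRham}(2) and \ref{lem:inflation} to $\cH^0$. Since $|a_0|=p^w-1$ is prime to $p$, there is exactly one $i\in[0,p)$ for which $k'=(k-i|a_0|)/p$ is an integer. Hence
\[
\hh^s_k(M)\leq\hh^s_{k'}(M_{(i)})+\text{(a small function)}.
\]
Passing to $k'$ and $M_{(i)}$ divides $|k|+|m|$ by $p$, up to a bounded error. After $O(\log(3+|k|+|m|))$ steps, the parameters lie in a fixed finite set, on which the dimensions are finite. The result follows.
\end{proof}

\begin{thm}
\label{thm:rank}
For each $s$ there is a constant $C=C(p,n,s)$ such that, for every standard family $M$ of size $\varsigma$,
\[
\dim H^s_{(k,m)}(M)\leq C\log^C(3+|k|+|m|+\varsigma).
\]
\end{thm}

\begin{proof}
Filter by the powers of $(p,v_1,v_2,\dots)$, so that $\gr(A/p)=Q/a_0$ with the $0$-grading. The comodule $N_m/z_0$ is the cokernel of
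\[
[p](x):(A/p)((x))/x^{m-p}\to(A/p)((x))/x^m ,
\]
where the quotients are by the indicated multiples of $(A/p)[[x]]$. The associated graded morphism is multiplication by $a(x)$, which is injective. Thus $\gr(N_m/z_0)=W_m/z_0$. These filtrations are finite in each degree, so the algebraic Novikov spectral sequence \cite[Theorem 4.4.4]{Rav} gives
\[
\dim H^s_k(A/p)\leq\hh^s_k(Q/a_0),\qquad \dim H^s_k(N_m/z_0)\leq\hh^s_k(W_m/z_0).
\]
The right hand sides are small, by Proposition \ref{prop:graded} with Lemmas \ref{lem:twist} and \ref{lem:inflation}. This proves the theorem for $B$ and $N/z_0$.

Any other standard family is obtained from one of these by taking at most one kernel of a power of $\pi$ and at most $n$ cokernels of morphisms $y_h^r$. The long exact sequences complete the proof.
\end{proof}

\section{Restricting to a line of bidegrees}
\label{sect:count}

A Greek letter family occupies bidegrees of the form $\bd+t\be$. Along such a line, Theorem \ref{thm:rank} leaves room for very few long $y_h$-towers, and this forces a vanishing result below cohomological degree $n-h$.

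\subsection{The counting argument}

\begin{nota}
For integers $X\geq1$ and $\mu\geq\lambda\geq1$, a standard family $M$ and $\bd\in\Z^2$, put
\[
\rk^s(M,\bd;\mu,\lambda)=\sum_{t=1}^X\mathrm{rank}\Big(H^s_{\bd+t\be}(M/\fm^\mu)\to H^s_{\bd+t\be}(M/\fm^\lambda)\Big).
\]
This does not increase if $\mu$ is increased or $\lambda$ is decreased.
\end{nota}

\begin{prop}
\label{prop:count}
There is an integer $C=C(p,n)$ with the following property. Let $M$ be standard of level $h$ and let $s<n-h$. Let $\lambda\geq 2$ be an integer which is at least $\log X$, $|\bd|$ and the size of $M$. If $\lambda^C\leq X$, then
\[
\rk^s(M,\bd;\lambda^C,\lambda)\leq X/\lambda .
\]
\end{prop}

\begin{proof}
Write $M=M(c,\fb)$. The proof is by descending induction on $h$, the case $h=n$ being vacuous. For a given $h$, the case $c<\infty$ is proved before the case $c=\infty$. Call a number \emph{moderate} if it is bounded by a power of $\lambda$ whose exponent depends only on $p$ and $n$. Finitely many moderate numbers are chosen below. The constant $C$ is fixed last, so that they are all at most $\lambda^C$, hence at most $X$.

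\emph{An operator along the line.} Let $r_0$ be the least power of $p$ with $r_0\geq\lambda$, and put $b=(p-1)(p^n-p^h)$. There are identities
\[
(p^{n+1}-1)\be_h=(p^{h+1}-1)\be+(-b,b),\qquad (p^n-1)\be_h=(p^h-1)\be+(0,b).
\]
Hence, by Lemma \ref{lem:standard},
\[
\phi=\begin{cases}x^{-r_0b}\,y_h^{r_0(p^{n+1}-1)}&(c<\infty)\\ \pi^{r_0b}\,y_h^{r_0(p^n-1)}&(c=\infty)\end{cases}
\]
is an endomorphism of $M$ of bidegree $\kappa\be$, with $\kappa$ moderate. Moreover $\kappa>0$, since $h\geq1$ when $c=\infty$. The endomorphism of $M/\fm^\lambda$ induced by $\phi$ is zero.

Let $r_1\geq r_0$ be a moderate power of $p$, to be specified, and put
\[
\overline M=M/(z_h^{r_1},\dots,z_{n-1}^{r_1}),\qquad U_t=H^s_{\bd+t\be}(\overline M).
\]
The projection $M/\fm^{nr_1}\to M/\fm^\lambda$ factors across $\overline M$. It therefore suffices to show that the images of $U_1,\dots,U_X$ in $H^s(M/\fm^\lambda)$ have total dimension at most $X/\lambda$.

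\emph{Long towers.} The family $\overline M$ is standard, of size at most $X$. By Theorem \ref{thm:rank}, $\dim U_t\leq D$ for $1\leq t\leq 2X$, where $D$ is a moderate integer which does not depend on $r_1$. Put $\ell=6\lambda D$. As $\ell\kappa\leq X$, Lemma \ref{lem:towers} gives
\begin{equation}
\label{eqn:first}
\sum_{t=1}^X\dim U_t/(\mathrm{im}\,\phi+\ker\phi^\ell)\leq 2XD/\ell=X/3\lambda .
\end{equation}
The image of $\phi$ maps to zero in $H^s(M/\fm^\lambda)$, so it remains to consider $\ker\phi^\ell$.

\emph{Short towers.} Let $r$ be the least power of $p$ with $r\geq\ell r_0p^{n+1}$, and let $M'$ be the cokernel of $y_h^r$ on $M$. Put $\bd'=\bd+r\be_h$. The inductive hypothesis for $M'$, with a larger moderate value of $\lambda$, provides a moderate $\mu\geq\lambda$ such that
\begin{equation}
\label{eqn:second}
\rk^{s-1}(M',\bd';\mu+r,\lambda+r)\leq X/3\lambda .
\end{equation}
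Require that $r_1\geq\mu+r$. Let $K_t\subset U_t$ consist of those $\xi\in\ker\phi^\ell$ for which $y_h^r\xi$ maps to zero in $H^s(M/\fm^{\mu+r})$. Then $r_1$ can be chosen so that
\begin{equation}
\label{eqn:third}
\sum_{t=1}^X\dim\,(U_t\cap\ker\phi^\ell)/K_t\leq X/3\lambda .
\end{equation}
Indeed, if $c<\infty$, then $y_h^r$ kills $\ker\phi^\ell$ and the sum is zero. If $c=\infty$, put $c'=\ell r_0b$ and $M''=M(c',\fb)$. For $\xi\in\ker\phi^\ell$ one has $\pi^{c'}y_h^r\xi=0$. By (\ref{eqn:pi}), the image of $y_h^r\xi$ in $H^s(M/\fm^{r_1})$ comes from $H^s(M''/\fm^{r_1})$. The sum is therefore at most $\rk^s(M'',\bd';r_1,\mu+r)$. By the case of finite $c$, this is at most $X/3\lambda$ for a suitable moderate $r_1$.

Finally, let $\xi\in K_t$. By (\ref{eqn:y}), its image in $H^s(M/\fm^\mu)$ is the boundary of a class in $H^{s-1}(M'/\fm^{\mu+r})$. By naturality, its image in $H^s(M/\fm^\lambda)$ is the boundary of the reduction of that class to $H^{s-1}(M'/\fm^{\lambda+r})$. So the images of the $K_t$ have total dimension at most the left hand side of (\ref{eqn:second}). Adding (\ref{eqn:first}), (\ref{eqn:second}) and (\ref{eqn:third}) gives the result.
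\end{proof}

\subsection{Cohomology for almost all $t$}

Fix a set $\cT$ of positive integers which does not have density zero. For abelian groups $G_t$, let $\prod'G_t$ be the quotient of $\prod_{t\in\cT}G_t$ by the sequences whose support has density zero. This is an exact functor.

\begin{defn}
Put $\lambda(t)=\lceil\log t\rceil+2$. For $M$ a standard family or $N$, and $\bd\in\Z^2$, define the pro-abelian group
\[
\Hhat^s_\bd(M)=\Big\{\sideset{}{'}\prod H^s_{\bd+t\be}\big(M/\fm^{\lambda(t)^a}\big)\Big\}_{a\geq1}.
\]
\end{defn}

Adding a constant to the exponents $\lambda(t)^a$ gives an isomorphic pro-group. Hence (\ref{eqn:y}) and (\ref{eqn:pi}) induce long exact sequences for $\Hhat^*$.

\begin{cor}
\label{cor:vanish}
If $M$ is standard of level $h$ and $s<n-h$, then $\Hhat^s_\bd(M)=0$ for all $\bd$.
\end{cor}

\begin{proof}
Given $a$ and a large $X$, apply Proposition \ref{prop:count} with $\lambda=\lambda(X)^a$. For $\sqrt X\leq t\leq X$, one has $\lambda(t)^a\leq\lambda$ and $\lambda^C\leq\lambda(t)^{2aC}$. Thus the transition map from index $2aC$ to index $a$ is non-zero for at most $\sqrt X+X/\lambda=o(X)$ values $t\leq X$.
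\end{proof}

\section{The image of the twisted transfer}
\label{sect:transfer}

Corollary \ref{cor:vanish} is now applied to each connecting morphism in the chromatic factorization of a Greek letter element.

\subsection{The algebraic statement}

Suppose that the elements $\alpha^{(n+1)}(1,i_0,\dots,i_{n-1};t)$ are defined for the multiples $t$ of $i_n$. Let
\[
\overline\alpha_t\in H^n_{g(t)}(A/p),\qquad g(t)=t(p^{n+1}-1)-\sum_{j<n}i_j(p^{j+1}-1),
\]
be the image of $v_{n+1}^t\in H^0(A/(p,v_1^{i_0},\dots,v_n^{i_{n-1}}))$ under the $n$ connecting morphisms. Fix $m_0\in\Z$ and put
\[
m(t)=m_0+t\sigma_n,\qquad k(t)=g(t)-m(t).
\]
Then $(k(t),m(t)+1)=\bd+t\be$ for a fixed $\bd$. Let $\iota:A/p\to N_{m(t)+1}$ be multiplication by $x^{m(t)}$; up to a shift, this is the inclusion of $B$ in $N$.

\begin{prop}
\label{prop:algebraic}
For almost all multiples $t$ of $i_n$, the class $\iota_*(\overline\alpha_t-\eta)\in H^n(N_{m(t)+1})$ is non-zero for every $\eta$ in the image of $H^n_{g(t)}(A)\to H^n_{g(t)}(A/p)$.
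\end{prop}

\begin{proof}
Suppose that $\iota_*(\overline\alpha_t-\eta_t)=0$ for all $t$ in a set $\cT$ of positive upper density. The slopes of $k(t)$ and $g(t)$ are prime to $p$, so each is divisible by $p^\nu$ on a set of density $p^{-\nu}$. After shrinking $\cT$, their $p$-adic valuations may be assumed to be bounded on $\cT$. The sequences $(\overline\alpha_t)$ and $(\eta_t)$ define elements $\overline\alpha$ and $\eta$ of $\lim\Hhat^n_\bd(B)$. Since $\lim$ is left exact, the three statements below give a contradiction.

\emph{The element $\overline\alpha$ is non-zero.} Let $r$ be a power of $p$ which is at least each of $i_0,\dots,i_{n-1}$, and put $M^h=M(1,(z_0^r,\dots,z_{h-1}^r))$. Up to shifts, this is $A/(p,v_1^r,\dots,v_h^r)$. The class $\overline\alpha_t$ depends only on the fraction $v_{n+1}^t/v_1^{i_0}\cdots v_n^{i_{n-1}}$ (see \cite[Section 3]{MRW}). Rewriting this with denominator $v_1^r\cdots v_n^r$ exhibits $\overline\alpha_t$ as the image of a non-zero primitive of $M^n$. As $\fm$ acts nilpotently on $M^n$, these primitives define a non-zero element of $\lim\Hhat^0(M^n)$. Each connecting morphism
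\[
\Hhat^{n-h-1}(M^{h+1})\to\Hhat^{n-h}(M^h)
\]
is a monomorphism, because $\Hhat^{n-h-1}(M^h)=0$ by Corollary \ref{cor:vanish}.

\emph{The element $\eta$ is zero.} Define $\Hhat^n(A)$ in the same way as above, from the groups $H^n_{g(t)}(A/I_{n+1}^{\lambda(t)^a})$. The exact sequences
\[
0\to A/I_{n+1}^\mu\xrightarrow{\ p\ }A/I_{n+1}^{\mu+1}\to A/(p,I_{n+1}^{\mu+1})\to0
\]
show that the kernel of $p$ on $\Hhat^n(A)$ is a quotient of $\Hhat^{n-1}_\bd(B)=0$. By Lemma \ref{lem:adams}, a power of $p$ kills $\Hhat^n(A)$. Hence this pro-group is zero, and $\eta$ comes from its limit.

\emph{The morphism $\Hhat^n_\bd(B)\to\Hhat^n_\bd(N)$ is a monomorphism.} By (\ref{eqn:pi}), it suffices to show that $\Hhat^{n-1}_{\bd-(0,1)}(N)=0$. In every bidegree, the kernel of $y_0$ on $\Hhat^{n-1}(N)$ is a quotient of $\Hhat^{n-2}(N/z_0)$, and the kernel of $\pi$ is a quotient of $\Hhat^{n-1}(B)$. Both vanish by Corollary \ref{cor:vanish}. So $p=\pi^{p-1}y_0$ is a monomorphism on $\Hhat^{n-1}_{\bd-(0,1)}(N)$. It is also nilpotent there, by Lemma \ref{lem:adams}.
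\end{proof}

\subsection{Passage to homotopy}

\begin{thm}
\label{thm:transfer}
Suppose that $1\leq n\leq 2p-2$. For almost all multiples $t$ of $i_n$, the element $\alpha^{(n+1)}(1,i_0,\dots,i_{n-1};t)$ is essential on the bottom cell of $L_{-2m(t)}$. Equivalently, it is not in the image of the twisted transfer $\tau_{-2m(t)}$.
\end{thm}

\begin{proof}
Take a large $t$ for which the conclusion of Proposition \ref{prop:algebraic} holds, and write $m=m(t)$ and $g=g(t)$. By construction, the element lifts to a class $\overline w\in\pi_{2g-n}(S^0/p)$. By the geometric boundary theorem \cite[Theorem 2.3.4]{Rav}, $\overline w$ has Adams-Novikov filtration at least $n$ and is represented by $\pm\overline\alpha_t$.

Suppose that the element is null on the bottom cell of $L_{-2m}$. Then there is a class $w'\in\pi_{2g-n}S^0$ such that $\overline w-w'$, on the bottom Moore spectrum of $\Sigma L_{-1-2m}$, is null in $\Sigma L_{-1-2m}$. Since $q$ divides $2g$, the $E_2$-term of the sphere in this stem lies in positive filtrations congruent to $n$ modulo $q$. As $n\leq q$, the class $w'$ has filtration at least $n$.

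It follows that a class $\iota_*(\overline\alpha_t-\eta)$ as in Proposition \ref{prop:algebraic} is hit by a differential in the Adams-Novikov spectral sequence of $\Sigma L_{-1-2m}$. However, each summand of this spectrum has its $BP$-homology in a single residue class modulo $q$. Non-zero differentials therefore have length at least $q+1>n$, a contradiction.
\end{proof}

\section{The root invariants}
\label{sect:root}

It remains to identify the image under $u$ of a Greek letter element. Dimensions in this section are topological, and $d_h=2p^h-2$.

\subsection{Filtered Smith-Toda complexes}

Let $p\geq7$. Write $v_h$ for the usual self map of $V(h-1)$, for $0\leq h\leq3$, where $V(-1)=S^0$. The construction below is a filtered version of the use of Smith-Toda complexes in the calculation of $R(\alpha_t)$ in \cite{MR93}.

For a filtered spectrum $F=(\cdots\to F^{j+1}\to F^j\to\cdots)$ with colimit $F^{-\infty}$, put $\gr^jF=F^j/F^{j+1}$ and $F_{\leq j}=F^{-\infty}/F^{j+1}$. A morphism \emph{of filtration $i$} is a map of diagrams $F^\bullet\to G^{\bullet+i}$ in the $\infty$-category of spectra. Two standard facts are used. A morphism of filtration $i$ lifts to filtration $i+1$ if and only if each map $\gr^jF\to\gr^{j+i}G$ is null. Inverting the shift maps $F^{\bullet+1}\to F^\bullet$ gives a triangulated category $\mathcal D$, in which every morphism is represented by a morphism of some filtration (cf.\ \cite[Theorem 3.6]{Bal}).

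\begin{nota}
Let $F_0$ be the filtered spectrum in which $F_0^{j+1}$ is the fibre of $u:S^0\to\Sigma P_{-qj-1}$. Put $\theta=x^{p-1}$, and let $\overline N_j=BP_*(\Sigma P_{-qj-1})$. This is the summand of $N_{(p-1)j+1}$ generated by the $\theta^i$ with $i\leq j$.
\end{nota}

The next lemma is used to show that maps are determined by $BP$-homology.

\begin{lem}
\label{lem:rigid}
Let $K$ be a finite spectrum with cells in dimensions congruent to $0,1,2,3$ modulo $q$. Let $G$ be a finite spectrum with $BP_*G$ in dimensions divisible by $q$. Suppose that, in stems $\leq\dim K$, the Adams-Novikov $E_2$-term of $G$ lies in filtrations $\leq4$. Then a map $K\to G$ which is zero in $BP$-homology is null.

The hypothesis on $G$ holds in the following cases.
\begin{enumerate}
\item $G$ is $V(0)$ or $V(1)$, and $\dim K<2pq-4$.
\item $BP_*G$ is free over $A/I_3$ on generators of dimensions $0,q,\dots,(p-1)q$; its reduction $BP_*G\otimes_A\Fp$ is cofree over the quotient $\Fp[t_1]/t_1^p$ of $\cP$; and $\dim K<2p^2q-4$.
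\end{enumerate}
\end{lem}

\begin{proof}
For $d\leq\dim K$, the group $\pi_dG$ is zero if $d\equiv1,2,3$, and embeds in $BP_dG$ if $d\equiv0$. Suppose that the map is null on the skeleton $K^{d-1}$, so that it factors across $K/K^{d-1}$. If $d\equiv0$, then $BP_{d-1}K^{d-1}=0$, so the factorization is zero on $BP_d$. In all cases it is null on the $d$-cells, and the first statement follows by induction.

By the algebraic Novikov and May spectral sequences, the $E_2$-term in case (1) is bounded above by
\[
BP_*G\otimes\Lambda(h_{i,j})\otimes\Fp[b_{i,j}]\qquad(i\geq1,\ j\geq0).
\]
Here $h_{i,j}$ has filtration $1$ and stem $p^jd_i-1$, and $b_{i,j}$ has filtration $2$ and stem $p^{j+1}d_i-2$. All these generators except $h_{1,0}$ have stem at least $pq-2$. In the stated range, the filtration is thus at most $3$.

In case (2), apply the Cartan-Eilenberg spectral sequence for the quotient $\bigotimes_i\Fp[t_i]/t_i^p$ of $\cP$ before the May spectral sequence. Cofreeness removes $h_{1,0}$ and $b_{1,0}$ and replaces $BP_*G$ by $A/I_3$. The remaining generators, except $h_{1,1}$ and $h_{2,0}$, have stem at least $p^2q-2$. In the stated range, the filtration is thus at most $4$.
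\end{proof}

\begin{prop}
\label{prop:filtered}
For $0\leq h\leq2$ there are filtered spectra $F_h$ under $F_0$ and morphisms $f_h:\Sigma^{d_h}F_h\to F_h$ with the following properties.
\begin{enumerate}
\item In $\mathcal D$, $F_h\cong V(h-1)\wedge F_0$ and $f_h=v_h\wedge1$. In particular, $F_h^{-\infty}\simeq V(h-1)$.
\item $BP_*(F_h)_{\leq j}=\overline N_j/\fz_h$, and $\gr^jF_h\simeq\Sigma^{-qj}V(h)$ with generator $\theta^j$.
\item Any representative of $f_h$ of filtration $i\leq p^h$ induces multiplication by $y_h=\theta^{p^h}z_h$ from $\overline N_j/\fz_h$ to $\overline N_{j+i}/\fz_h$.
\item For $h\leq1$, $f_h$ has filtration $p^h$, and $F_{h+1}^j$ is the cofibre of $\Sigma^{d_h}F_h^{j-p^h}\to F_h^j$. On colimits and on $\gr$, this gives the cofibre sequences defining $V(h)$ and $V(h+1)$, up to sign.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $F_h$ has been constructed, with (2) and the isomorphism in (1); this holds for $h=0$. Define $f_h$ by (1).

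The pro-module $\{BP_*F_{\leq j}\}_j$ is a functor on $\mathcal D$, and $F_0\to F_h$ induces a surjection. On the bottom cell, the self map $v_h$ has Hurewicz image $v_h$. So $f_h$ acts on the pro-module as multiplication by $v_h$, which equals $y_h$ by Lemma \ref{lem:z}. The transition maps are surjective, hence (3) follows.

Let $h\leq1$. A representative of filtration $i\leq p^h$ induces maps $\Sigma^{d_h+qi}V(h)\to V(h)$ on $\gr$. By (3), in $BP$-homology these are zero if $i<p^h$ and are $-v_{h+1}$ if $i=p^h$. The source has dimension at most $(p+2)q+2$, so Lemma \ref{lem:rigid}(1) applies. Hence $f_h$ lifts step by step to filtration $p^h$, and then induces the self map $-v_{h+1}$ on $\gr$. Define $F_{h+1}$ by (4). Property (1) holds by comparing cofibres in $\mathcal D$, and (2) holds because multiplication by $y_h$ is injective.
\end{proof}

\subsection{The root invariant of $\beta_t$}

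\begin{prop}
\label{prop:lower}
Let $p\geq7$ and $t\geq1$. In $\Sigma P_{-q(tp^2-p-1)}$, the class $u\beta_t$ is the image of a unit multiple of $\gamma_t$ on the bottom cell.
\end{prop}

\begin{proof}
Consider the coarser filtration $j\mapsto F_2^{pj-p+1}$, with quotients $G_j=F_2^{pj-p+1}/F_2^{pj+1}$. Since $v_2\equiv\theta^{p^2}z_2$ modulo $\fz_2$, the module $BP_*G_j$ is free over $A/I_3$ on $\theta^{pj-p+1},\dots,\theta^{pj}$. In its reduction, the coaction is
\[
\theta^i\mapsto\theta^i+i\,t_1\theta^{i+1}+\cdots .
\]
The coefficient $i$ is a unit for $pj-p<i<pj$, so $\Sigma^{pqj}G_j$ is as in Lemma \ref{lem:rigid}(2).

A representative of $f_2$ of coarse filtration $i\leq p$ induces maps $\Sigma^{d_2}G_j\to G_{j+i}$. Measured from the bottom cell of the target, the source has dimension at most $(p^2+3p+2)q+3$, which is less than $2p^2q-4$. As in Proposition \ref{prop:filtered}(3), these maps induce multiplication by $\theta^{p^2}z_2$, which is zero if $i<p$. Hence $f_2$ lifts to coarse filtration $p$. This gives a homotopy commutative diagram
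\[
\xymatrix@C=1.5pc{
\Sigma^{d_2}V(1)\ar[r]\ar[d]_{v_2}&
\Sigma^{d_2}(F_2)_{\leq pj}\ar[d]&
\Sigma^{d_2}G_j\ar[l]\ar[d]&
\Sigma^{d_2}\gr^{pj}F_2\ar[l]\ar[d]^{-v_3}\\
V(1)\ar[r]&
(F_2)_{\leq pj+p^2}&
G_{j+p}\ar[l]&
\gr^{pj+p^2}F_2\ar[l]
}
\]
in which the right hand square commutes by a further application of Lemma \ref{lem:rigid}(2).

The spectrum $(F_2)_{\leq0}$ is connective, and the bottom cells of $V(1)$ and of $\gr^0F_2=V(2)$ have the same image in it, by the Hurewicz theorem. By induction on $t$, the classes $v_2^t\in\pi_*V(1)$ and $(-v_3)^t\in\pi_*V(2)$ have the same image in $(F_2)_{\leq tp^2}$.

Apply the connecting morphisms
\[
F_2^\bullet\to\Sigma^{q+1}F_1^{\bullet-p}\to\Sigma^{q+2}F_0^{\bullet-p-1}.
\]
By Proposition \ref{prop:filtered}(4), the class $u\beta_t$ in $(F_0)_{\leq tp^2-p-1}=\Sigma P_{-q(tp^2-p-1)-1}$ comes from the bottom Moore spectrum, where it is the projection of $\pm v_3^t$. Collapsing the bottom cell gives the result.
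\end{proof}

\begin{thm}
\label{thm:beta}
Let $p\geq7$. For every $t\geq1$, the coset $R(\beta_t)$ lies in a stem at least that of $\gamma_t$. For almost all $t$, it contains a unit multiple of $\gamma_t$.
\end{thm}

\begin{proof}
The first statement follows from Proposition \ref{prop:lower}. For the second, combine this with Theorem \ref{thm:transfer}, taking $n=2$, $i_0=i_1=i_2=1$ and $m_0=1-p^2$.
\end{proof}

\subsection{Higher Greek letter families}

Write $\rho=\mathbb C\oplus\overline\rho$ for the complex regular representation of $C_p$, and $\Phi^{C_p}$ for geometric fixed points. The following case of the equivariant periodicity theorem is required; see also \cite{BC} for earlier work on such self maps.

\begin{thm}[{\cite[Theorem 1.10, Examples 1.11 and 9.6]{BHLM}}]
\label{thm:BHLM}
Let $E$ be a compact $p$-local $C_p$-spectrum whose underlying spectrum has type $h+1$ and whose geometric fixed points have type $h\geq0$. For some $i>0$ there is a map
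\[
f:S^{i(p^h\rho-\mathbb C)}\wedge E\to E
\]
which is a $v_{h+1}$-self map of the underlying spectrum and a $v_h$-self map of $\Phi^{C_p}E$, both of exponent $i$.
\end{thm}

For $h=0$, the condition on $\Phi^{C_p}f$ says that it acts on rational homology by a scalar of valuation $i$. The deduction below uses the equivariant description of the root invariant due to Bruner and Greenlees \cite{BG}.

\begin{thm}
\label{thm:higher}
Let $p$ be a prime and $1\leq n\leq2p-2$. There are positive integers $i_0,\dots,i_n$, and generalized Moore spectra with self maps defining the two families below, such that
\[
R\big(\alpha^{(n)}(i_0,\dots,i_{n-1};t)\big)\quad\text{contains a unit multiple of}\quad\alpha^{(n+1)}(1,i_0,\dots,i_{n-1};t)
\]
for almost all multiples $t$ of $i_n$.
\end{thm}

\begin{proof}
Let $E_0$ be the cofibre of the composite $S^0\to C_{p+}\to S^0$ of the transfer and the collapse. Its underlying spectrum is $S^0/p$, and $\Phi^{C_p}E_0=S^0\vee S^1$.

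Suppose that $E_h$ has been constructed, that its underlying spectrum is a generalized Moore spectrum with exponents $(1,i_0,\dots,i_{h-1})$, and that $\Phi^{C_p}E_h=K_h\vee\Sigma K_h$, where $K_h$ has exponents $(i_0,\dots,i_{h-1})$. Theorem \ref{thm:BHLM} provides a self map $f_h$ of $E_h$. Replace it by an iterate, of exponent $i_h$, such that the underlying map induces $v_{h+1}^{i_h}$ and $\Phi^{C_p}f_h=g_h\vee\Sigma g_h$, where $g_h$ induces $v_h^{i_h}$. This is possible by the asymptotic uniqueness of self maps \cite{HS}. When $h=0$, the square of $\Phi^{C_p}f_0$ is a scalar, since $2\pi_1S^0=0$, and $g_0$ is $p^{i_0}$ up to a unit. Let $E_{h+1}$ be the cofibre of $f_h$.

For $t$ a multiple of $i_n$, compose the bottom cell of $E_n$ with $f_n^{t/i_n}$ and the $n$ connecting maps. This gives a map
\[
\zeta:S^{l+j\overline\rho}\to E_0,\qquad j=tp^n-\sum_{h<n}i_hp^h,
\]
for some integer $l$. Up to a unit, $\Phi^{C_p}\zeta$ is $\alpha:=\alpha^{(n)}(i_0,\dots,i_{n-1};t)$ on the summand $S^0$. The underlying map of the composite of $\zeta$ with $E_0\to S^1$ is $\alpha':=\alpha^{(n+1)}(1,i_0,\dots,i_{n-1};t)$.

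The composite $S^0\to C_{p+}\to EC_{p+}$ induces a morphism of cofibre sequences
\[
\xymatrix{
S^0\ar[r]\ar[d]&S^0\ar[r]\ar@{=}[d]&E_0\ar[r]\ar[d]&S^1\ar[d]\\
EC_{p+}\ar[r]&S^0\ar[r]&\widetilde EC_p\ar[r]&\Sigma EC_{p+}.
}
\]
Smash with $S^{-j\overline\rho}$ and take fixed points. Since $S^{\overline\rho}$ is $p$-locally equivalent to the sphere of $p-1$ copies of the standard character, the last map of the lower row becomes $u:S^0\to\Sigma L_{-qj}$, up to a unit. The right hand vertical map becomes restriction to the underlying sphere $S^{1-qj}$, followed by the inclusion of the bottom cell. Evaluating on $\zeta$ shows that $u\alpha$ is the image of a unit multiple of $\alpha'$ on the bottom cell.

Now $(p-1)j$ has the form $m_0+t\sigma_n$. By Theorem \ref{thm:transfer}, this image is non-zero for almost all $t$.
\end{proof}

\begin{rem}
The hypothesis $n\leq2p-2$ enters only in the proof of Theorem \ref{thm:transfer}, where it excludes contributions from lower Adams-Novikov filtration. Proposition \ref{prop:algebraic} holds for all $n$ and $p$.
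\end{rem}

\appendix
\section{Cohomological and counting lemmas}

The notation for $\cP$-comodules is that of Section \ref{sect:rank}.

\subsection{Frobenius and infinitesimal actions}

\begin{lem}
\label{lem:inflation}
For each $s$ there is a constant $C$ such that, if the comodule $M$ is of finite type and vanishes in degrees $<-e$, where $e\geq0$, then
\[
\hh^s_k(\Phi M)\leq\hh^s_k(M)+C\log^C(3+|k|+e)\max_{j<s,\ -e\leq k'\leq k}\hh^j_{k'}(M).
\]
\end{lem}

\begin{proof}
The quotient $\cP_1=\cP/(t_1^p,t_2^p,\dots)$ represents the kernel of Frobenius, and it coacts trivially on $\Phi M$. The Cartan-Eilenberg spectral sequence has the form
\[
H^j\big(\cP;H^{b}(\cP_1;\Fp)\otimes M\big)\Rightarrow H^{j+b}(\cP;\Phi M).
\]
The term $b=0$ contributes at most $\hh^s_k(M)$. For $b\geq1$, filter $H^b(\cP_1;\Fp)$ by degree, so that the quotients are trivial comodules. Only the degrees $\leq k+e$ contribute. Since $\cP_1=\bigotimes_i\Fp[t_i]/t_i^p$ with the $t_i$ primitive, these degrees have total dimension $O(\log^b(3+|k|+e))$.
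\end{proof}

Let $V$ be the comodule with basis $da_1,da_2,\dots$, identified with the span of the $a_i$ modulo $a_0$. For a comodule $M$ and $\xi\in M$, write the coaction as $\xi\otimes1+\sum_i\partial_i\xi\otimes t_i$, modulo the square of the augmentation ideal $\mathfrak n$ of $\cP$.

\begin{lem}
\label{lem:cartan}
The map $\nabla:M\to M\otimes V$ given by $\xi\mapsto\sum_i\partial_i\xi\otimes da_i$ is a morphism of comodules, and it induces zero on $H^*(\cP;-)$.
\end{lem}

\begin{proof}
The infinitesimal action $M\to M\otimes\mathfrak n/\mathfrak n^2$ is a morphism of comodules for the coadjoint structure on $\mathfrak n/\mathfrak n^2$. For $M=Q$ it sends $a_0$ to zero and $a_i$ to $a_0\otimes t_i$. Hence $t_i\mapsto da_i$ identifies $\mathfrak n/\mathfrak n^2$ with $V$, up to a shift. Thus $\nabla$ induces a morphism of $\delta$-functors $H^*(\cP;M)\to H^*(\cP;M\otimes V)$. It is zero on primitives and its source is universal, so it is zero.
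\end{proof}

\subsection{Counting towers}

\begin{lem}
\label{lem:towers}
Let $\kappa,\ell,X$ be positive integers, and let $\phi:U_t\to U_{t+\kappa}$ be linear maps, for $t\in\Z$. If $\dim U_t\leq D$ for $1\leq t\leq X+\ell\kappa$, then
\[
\sum_{t=1}^X\dim U_t/(\mathrm{im}\,\phi+\ker\phi^\ell)\leq(X/\ell+\kappa)D .
\]
\end{lem}

\begin{proof}
Filter $U_t$ by the images of the powers of $\phi$. The $i$th quotient is isomorphic to $U_{t-i\kappa}/(\mathrm{im}\,\phi+\ker\phi^i)$, which surjects onto $U_{t-i\kappa}/(\mathrm{im}\,\phi+\ker\phi^\ell)$ for $i<\ell$. So the terms indexed by $t,t-\kappa,\dots,t-(\ell-1)\kappa$ have sum at most $\dim U_t$. The interval $[1,X]$ is covered by $\kappa\lceil X/\ell\kappa\rceil$ such progressions, all contained in $[1,X+\ell\kappa]$.
\end{proof}

\end{document}
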